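# Planar graphs with the most spanning trees and determinants on flat spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $1+o(1)$, the largest number of spanning trees of a simple planar graph with $n$ vertices. It equals $C\beta^n n^{-11/30}$, where $\beta=5.0295\ldots$ is the growth constant of the triangular lattice. The constant $C$ is expressed through the maximum of the zeta-regularized determinant over flat spheres with twelve conical points of angle $5\pi/3$.

We also prove that the extremal graphs crystallize. Away from twelve patches of bounded size they are locally the triangular lattice, and their scaling limits are maximizers of the determinant.

**Contents.** 1. Introduction. 2. Flat spheres and their triangulations. 3. Crystallization, proofs of Theorems 1.1, 1.2. 4. Polyakov-type inequality for spanning trees.

## 1 Introduction

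By the matrix-tree theorem, the number $\tau(G)$ of spanning trees of a graph $G$ is a spectral invariant of its combinatorial Laplacian $\Delta_G$. When $G$ runs through the regular subdivisions of a fixed flat surface, this invariant is well understood. Finski [F1] proved that the rescaled spectra converge to the spectrum of the Friedrichs Laplacian. Kenyon [K2], Finski [F2] and Izyurov–Khristoforov [IK] expanded $\log\tau$, and the latter two works identify the zeta-regularized determinant in the constant term.

In those results the lattice and the surface are chosen in advance. We show that both are forced by an extremal problem which mentions no geometry. Let
$$T(n)=\max\{\tau(G): G\text{ is a simple planar graph with }n\text{ vertices}\}.$$
Rote [Ro] asked for the growth of $T(n)$. The triangular lattice gives the lower bound $\beta^{n-o(n)}$, where
$$\log\beta=\frac1{4\pi^2}\int_{[0,2\pi]^2}\log\big(6-2\cos x-2\cos y-2\cos(x+y)\big)\,dx\,dy,\qquad\beta=5.0295\ldots$$
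The best published upper bound known to us is $O(5.2852^n)$, due to Buchin–Schulz [BS].

To state our results, we fix some terminology. All triangulations are simplicial, and $|G|$ denotes the flat surface obtained by making each face of $G$ a unit equilateral triangle. The *charge* of a vertex $p$ is $k_p=6-\deg p$, and $p$ is a *defect* if $k_p\ne0$. On the sphere, the charges sum to $12$.

A *core* is a triangulation $X$ of the plane with a finite non-empty set of defects, whose total charge $k(X)$ is $1$ (a *charged* core) or $0$ (a *neutral* core). The simplest one is the cone $X_5$, whose only defect has degree $5$. In (3.12) we attach to each core a weight $w(X)>0$. For a charged core, $w(X)/w(X_5)$ is the limiting factor by which $\tau$ changes when $X$ is substituted for an isolated vertex of degree $5$.

Let $\mathcal M$ be the moduli space of flat spheres of area $1$ with twelve conical points of angle $5\pi/3$. For $S\in\mathcal M$, let $\det\Delta_S$ be the zeta-regularized determinant of the Friedrichs Laplacian. Our first main result is the following.

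**Theorem 1.1.** *The suprema $D_*=\sup_{S\in\mathcal M}\det\Delta_S$ and $w_*=\sup_{X\text{ charged}}w(X)$ are attained, and, as $n\to\infty$,*
$$T(n)\sim C_0\,w_*^{12}\,D_*\;\beta^n\,n^{-11/30},\qquad C_0=3^{-1/2}(2/\sqrt3)^{11/30}.$$

The second one describes the extremal graphs. They are triangulations, since adding an edge increases $\tau$.

**Theorem 1.2.** *There is $r>0$ with the following property. For $n$ large, every extremal graph $G_n$ is obtained from a triangulation with degrees $5$ and $6$ only by replacing twelve discs around the defects. The old and the new discs have at most $r$ vertices, and they lie at mutual distance at least $\sqrt n/r$.*

*Every sequence of extremal graphs with $n\to\infty$ has a subsequence along which $|G_n|$, rescaled to area $1$, converges in the Gromov–Hausdorff sense to some $S\in\mathcal M$ with $\det\Delta_S=D_*$. Along this subsequence, for every $j$,*
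$$\frac n{\sqrt3}\,\lambda_j(\Delta_{G_n})\to\lambda_j(\Delta_S).\tag{1.1}$$

**Remark 1.3.** By (2.2), the limit shapes correspond to maximizers of the explicit Möbius invariant function
$$\sum_{i<j}\log|a_i-a_j|+33\log\int_{\mathbb C}\prod_{i=1}^{12}|z-a_i|^{-1/3}\,dx\,dy .$$
We expect that the maximizer is the regular icosahedron, and that $w_*=w(X_5)$. We prove neither statement.

Let us comment on earlier work and on the methods. Applied to the subdivided icosahedron, [IK] gives $\tau\asymp\beta^nn^{-11/30}$ for $n=10k^2+2$. Kenyon [K1] conjectured the extremality of the square lattice, on the exponential scale, when edges are counted instead of vertices. In physics, triangulations weighted by a large power of $\tau$ model two-dimensional gravity with very negative central charge, see [BKKM], [AB].

The main difficulty is that an extremal graph has no a priori regularity. We obtain it from a discrete version of Polyakov's anomaly formula, which holds as an inequality for every triangulation. We combine it with a variant of the vortex ball construction of Jerrard [Je] and Sandier [Sa]. We then compare discrete and continuous heat traces, as in [IK]. Our graphs, however, are not subdivisions of a fixed surface, and they may contain neutral cores at all scales. The competitors are built using Thurston's description of flat spheres [Th].

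Section 2 contains the preliminaries and the construction of competitors. In Section 3 we prove Theorems 1.1, 1.2, assuming the Polyakov-type inequality. That inequality is established in Section 4.

**Notation.** We write $\kappa_p=k_p/6$ and $N(G)=\sum_p|k_p|$. For a triangulation of the sphere with $n$ vertices, we put
$$\hat\tau(G)=\tau(G)\,\beta^{-n}n^{11/30}.$$
Distances are measured in $|G|$. The letter $C$ denotes constants independent of $n$.

## 2 Flat spheres and their triangulations

In Section 2.1 we collect the facts on flat metrics that we need. In Section 2.2 we approximate flat spheres by triangulations with any large number of vertices.

### 2.1 Conformal coordinates and determinants

By [Tr], a flat sphere with conical angles $2\pi(1-\kappa_p)$ is the Riemann sphere with a metric
$$A^2\prod_p|z-z_p|^{-2\kappa_p}|dz|^2.\tag{2.1}$$
We use the formula of Aurell–Salomonson, proved by Kalvin [Ka, Theorem 1.1 and §3.2]:
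$$\log\frac{\det\Delta}{\rm Area}=B_0-\frac{\log A}3-\sum_p\Big(\frac{\kappa_p\,\phi_p}{6(1-\kappa_p)}+B(\kappa_p)\Big),\qquad\phi_p=\log A-\sum_{q\ne p}\kappa_q\log|z_p-z_q|.\tag{2.2}$$
Here $B_0$ is an absolute constant and $B$ is an explicit function. In particular, $\det\Delta_S$ is continuous on $\mathcal M$. For twelve angles $5\pi/3$, the ratio $\det\Delta/{\rm Area}$ scales like ${\rm Area}^{-11/30}$.

Similarly, by Huber's theorem on complete surfaces of finite total curvature (cf. [HT]), a core is isometric to $\mathbb C$ with a metric
$$\prod_p|\zeta-\zeta_p|^{-2\kappa_p}|d\zeta|^2.\tag{2.3}$$
The coordinate $\zeta$ is unique up to a Euclidean motion.

**Lemma 2.1.** *A charged core is isomorphic to $X_5$ outside compact sets. Every core contains a half-plane of the triangular lattice, bounded by a lattice line.*

*Proof.* Consider the developing map $\int\prod(\zeta-\zeta_p)^{-\kappa_p}d\zeta$ near infinity. For a charged core it equals $\frac65\zeta^{5/6}(1+O(1/\zeta))$, so the end is isometric to that of a cone of angle $5\pi/3$. Put $\omega=e^{i\pi/3}$. Up to a rotation, the vertices develop into a coset of $\mathbb Z[\omega]$ invariant under multiplication by $\omega^5$. As $1-\omega^5$ is a unit, this coset is $\mathbb Z[\omega]$. This gives both claims.

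For a neutral core the developing map is $\zeta+O(\log|\zeta|)$, with derivative tending to $1$. It is univalent on the far part of a sector of opening $3\pi/2$, and the image contains a lattice half-plane. ∎

### 2.2 Triangulations with a prescribed number of vertices

We call a sequence $G_n$ of triangulations of the sphere, with $n\to\infty$ vertices, *crystalline* with cores $X^1,\ldots,X^m$ if its defects split into clusters $Z_1,\ldots,Z_m$ such that:

* the clusters have bounded diameters, and their mutual distances tend to infinity;
* $G_n$, seen from $Z_i$, converges locally to $X^i$;
* $X^1,\ldots,X^{12}$ are charged and the other cores are neutral;
* $Z_1,\ldots,Z_{12}$ lie at mutual distance at least $\sqrt n/C$.

We say that $G_n$ *tends to* $S$ if $|G_n|$, rescaled to area $1$, converges to $S$ in the Gromov–Hausdorff sense.

**Proposition 2.2.** *There is a dense subset $\mathcal M_0\subset\mathcal M$ such that for any $S\in\mathcal M_0$ and any twelve charged cores, there is a crystalline sequence with these cores which tends to $S$ and is defined for all large $n$.*

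*Proof.* By Lemma 2.1, substituting a charged core for $X_5$ changes the number of vertices by a fixed integer. So we may assume that all the cores are $X_5$.

Given $S\in\mathcal M$, join the conical points in pairs by six geodesics of minimal total length. They are disjoint, since a crossing could be shortened. Cut $S$ along each of them. Into each cut insert two isosceles triangles with base angles $\pi/6$, glued to each other along their legs. We obtain a flat sphere $S'$ with six conical points of angle $4\pi/3$.

The surface $S$ is recovered by excision from $S'$ and the vector $y\in\mathbb C^6$ that records one leg at each apex. The excision is defined and continuous for all nearby data. Surfaces tiled by equilateral triangles are, up to scale, the points with period coordinates in $\mathbb Q(\omega)$, so they are dense, cf. [Th]. Let $\mathcal M_0$ consist of the surfaces obtained by excision from such $S'$.

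Scale $S'$ so that its tiles have side $1$, and let $n_0+2$ be its number of vertices. Subdivide each tile into $h^2$ triangles and dilate by $h$. Perform the excision with a vector $Y\in\mathbb Z[\omega]^6$ such that $Y/h$ is close to $y$. The gluing maps are rotations by $\pi/3$ about lattice points. Hence we get a triangulation with degrees $5$ and $6$ and with $n_0h^2+2-|Y|^2$ vertices.

Given $n$, choose $h$ so that $m:=n_0h^2+2-n=h^2|y|^2+O(h)$. It remains to find $Y$ with $|Y|^2=m$ and $Y/\sqrt m\to y/|y|$. This is possible because the solutions equidistribute on the sphere, cf. [Iw, Chapter 11]. Indeed, $|Y_1|^2+|Y_2|^2$ represents all non-negative integers, so there are at least $m^4/C$ solutions. The Weyl sums are $O(m^3)$ by Hecke's bound for cusp forms. ∎

## 3 Crystallization, proofs of Theorems 1.1, 1.2

The main theorems follow from two statements. The first is proved in Section 3.1.

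**Theorem 3.1.** *There are $\alpha,C>0$ such that $\hat\tau(G)\le Ce^{-\alpha N(G)}$ for every triangulation of the sphere. Any sequence with $n\to\infty$ and $\inf\hat\tau(G_n)>0$ has a crystalline subsequence.*

The second is proved in Sections 3.2, 3.3.

**Theorem 3.2.** *A crystalline sequence with cores $X^1,\ldots,X^m$ has a subsequence which tends to some $S\in\mathcal M$, satisfies (1.1), and satisfies*
$$\hat\tau(G_n)\to C_0\det\Delta_S\prod_{i=1}^m w(X^i).\tag{3.1}$$

We first deduce that neutral cores are never profitable.

**Lemma 3.3.** *If a neutral core $Y$ occurs in a crystalline sequence, then $w(Y)<1$.*

*Proof.* Fix $S\in\mathcal M_0$. Apply Proposition 2.2 to the cores $X,X_5,\ldots,X_5$. Theorems 3.1, 3.2 then give $w(X)\le Ce^{-\alpha N(X)}$ for all charged $X$.

Remove a lattice half-plane, far from the defects, from each of $X$ and $Y$. Join the remaining parts by a lattice strip of $j$ rows. This gives a charged core $X(j)$. For each $j$, take a sufficiently late term of the sequence with cores $X(j),X_5,\ldots,X_5$. These terms form a crystalline sequence with cores $X,X_5,\ldots,X_5,Y$, which tends to $S$. By (3.1), $w(X(j))\to w(X)w(Y)$.

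Iterating $l$ times, we get $w(X_5)w(Y)^l\le Ce^{-\alpha lN(Y)}$. Now let $l\to\infty$. ∎

*Proof of Theorems 1.1, 1.2.* Let $G_n$ be extremal. By Proposition 2.2, (3.1) and the continuity of the determinant,
$$\liminf\hat\tau(G_n)\ge C_0w_*^{12}D_*.\tag{3.2}$$
By Theorem 3.1, $w_*$ and $D_*$ are finite, and every subsequence of $G_n$ has a crystalline subsequence. Apply Theorem 3.2 to it.

By Lemma 3.3, the limit (3.1) is at most $C_0w_*^{12}D_*$. Equality requires that there are no neutral cores, that $w(X^i)=w_*$ for all $i$, and that $\det\Delta_S=D_*$. By (3.2), equality holds. This proves Theorem 1.1 and the second part of Theorem 1.2.

By Lemma 2.1, the first part of Theorem 1.2 holds, with some $r$, along any crystalline sequence without neutral cores. If no single $r$ worked, a sequence of counterexamples would have such a subsequence, which is a contradiction. ∎

### 3.1 Growth of islands, a proof of Theorem 3.1

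We rely on the following estimate, to which Section 4 is devoted.

**Theorem 3.4** (Polyakov-type inequality). *There are $\alpha,C_1>0$ with the following property. Let $G$ be a triangulation of the sphere and $v_0$ a vertex. Let $\psi$ be a Lipschitz function on $|G|$ which is constant on the ball of radius $10$ around $v_0$ and around each defect. Then*
$$n\log\beta-\log\tau(G)\ge2\alpha N(G)+J(\psi),$$
*where*
$$J(\psi)=\sum_p\kappa_p\big(\psi(p)-\psi(v_0)\big)-\frac3{4\pi}\int|\nabla\psi|^2-C_1\int|\nabla\psi|^3.$$

Note that $J$ is additive on functions whose gradients have essentially disjoint supports. We build the test functions from a growth process. Write $N=N(G)$.

Fix a large constant $r_0\ge10$ and a base point $x$ at distance $R>4r_0N$ from the set of defects. Consider closed balls of radii $r_p\le R/2$ around the defects. Let $\Omega$ be the component of the complement of their union that contains $x$. The components of $|G|\setminus\Omega$ are called *islands*. An island is connected and has connected complement, so it is simply connected.

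For an island $U$, put $k(U)=\sum_{p\in U}k_p$ and
$$\ell_U(s)=8r_0e^s\sum_{p\in U}|k_p|.$$
At time $s=0$ all radii equal $r_0$. If $k(U)>0$, the radii of the defects in $U$ grow with speed $3\ell_U(s)/(5\pi)$. The other radii stay fixed. The partition of the defects into islands coarsens at most $N$ times, and we call these events *mergers*. Since $r_p\le2r_0Ne^s$, we may run the process until the time $s_1=\log(R/(4r_0N))$.

**Lemma 3.5.** *Between mergers, the length of the boundary of an island with $k(U)>0$ increases at rate at most $\frac{6-k(U)}5\ell_U$. At all times, every island satisfies ${\rm length}(\partial U)\le\ell_U$.*

*Proof.* This is Fiala's argument for parallel curves [Fia]. The boundary $\partial U$ consists of finitely many circular arcs of radii at least $r_0$, which meet at reentrant corners. A parallel displacement by $h$ stretches each arc by a factor at most $1+h/r_0$, and it may erase parts of the arcs. So the length has no upward jumps.

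Except at finitely many times, $\partial U$ is a simple closed curve. The derivative of its length in $h$ is then at most its total turning, because a reentrant corner of exterior angle $\vartheta$ contributes $-2\tan(\vartheta/2)\le-\vartheta$. By Gauss–Bonnet, the total turning is $\frac\pi3(6-k(U))$. This proves the first claim.

At $s=0$ the length is at most $\sum_{p\in U}\frac\pi3r_0\deg p\le\ell_U$. At a merger, the new boundary lies in the union of the old ones, and $\ell_U$ is additive. Since $\ell_U'=\ell_U$, the second claim follows. ∎

For $0\le s_0\le s_1$, define
$$\psi(y)=\frac1{15}\int_{s_0}^{s_1}\sum_{k(U)>0}k(U)\,\mathbf 1_{U(s)}(y)\,ds,\qquad K(s)=\sum_{k(U)>0}k(U)^2.\tag{3.3}$$
The function $\psi$ is Lipschitz. It is constant on each island of time $s_0$ and vanishes on $B(x,R/2)$. Moreover, $\sum\kappa_p\psi(p)=\int K/90$.

During the time $ds$, the boundary of $U$ sweeps an area of at most $3\ell_U^2\,ds/(5\pi)$. On this region $|\nabla\psi|=\pi k(U)/(9\ell_U)\le e^{-s}/r_0$. Off the swept regions the gradient vanishes. Hence $\frac3{4\pi}\int|\nabla\psi|^2\le\int K/180$. If $r_0$ is large enough and $\psi(v_0)=0$, we obtain
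$$J(\psi)\ge\int_{s_0}^{s_1}\frac{2-e^{-s}}{360}\,K(s)\,ds.\tag{3.4}$$
The same bound holds if the island containing $v_0$ is left out of both sums in (3.3).

*Proof of Theorem 3.1.* Take for $x=v_0$ a vertex at maximal distance $R$ from the defects. Each point is joined to its nearest defect by a straight segment of length at most $R+1$. Therefore
$$n\le CN(R+1)^2.\tag{3.5}$$
Let $\psi_0=\frac23\log d$, where $d$ is the distance to $v_0$ truncated to the interval $[10,R/2]$. Circles of radius $r<R$ around $v_0$ have length at most $2\pi r$. Since $\sum\kappa_p=2$, we get $J(\psi_0)\ge\frac23\log R-C$.

The total charge is $12$, so $K\ge12$. Applying Theorem 3.4 to $\psi_0+\psi$ gives
$$n\log\beta-\log\tau\ge2\alpha N+\frac{11}{15}\log R-\frac{\log N+s_0}{15}+\frac1{360}\int_{s_0}^{s_1}(K-12)\,ds-C(r_0).\tag{3.6}$$
With $s_0=0$, (3.5) and (3.6) give the first claim. If $R\le4r_0N$, then $n\le CN^3$, and the claim follows from Theorem 3.4 with $\psi=0$.

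Now assume that $\inf\hat\tau(G_n)>0$. By (3.5) and (3.6), $N$ is bounded, $R\asymp\sqrt n$, and the set of times with $K>12$ has bounded measure.

The equality $K=12$ means that twelve islands have charge $1$ and all others are neutral. After such a time, $K$ cannot decrease. Hence $K=12$ on an interval $[s_0,s_1-C]$ with $s_0\le C$. During this interval the twelve charged islands grow with speed at least $e^s$ and do not meet. So at time $s_0$ they are at mutual distance at least $\sqrt n/C$.

We claim that the islands of time $s_0$ have bounded diameters. If not, then along a subsequence one of them, $U$, contains a point $x'$ at distance $R'\to\infty$ from the defects. Run a second process with base point $x'$. Choose its initial radius bounded, but so large that the initial balls cover $\partial U$. The complement of $U$ then lies in a single island $W$ of the second process, and $v_0\in W$.

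Define $\psi'$ by (3.3) for the whole second process, leaving out $W$. It vanishes outside $U$, whereas $\psi_0+\psi$ is constant on $U$. So $J(\psi')$ may be added to the right-hand side of (3.6).

At a time when no island other than $W$ is positive, we have $k(W)\ge12$. By Lemma 3.5, the length of $\partial W$ is then at most $\ell_W$ and decreases at rate at least $\ell_W$. Between two mergers, this can last for a time at most $1$. Thus (3.4) gives $J(\psi')\ge\frac1{360}\log R'-C\to\infty$, which contradicts $\inf\hat\tau(G_n)>0$. The claim is proved.

Pass to a subsequence along which each distance between two defects is either bounded or tends to infinity. This defines the clusters. The degrees are bounded, so we may assume that the local limits exist.

For every large $r_0$ and all large $n$, each island of time $s_0$ contains exactly one cluster, together with its $r_0$-neighborhood. Hence the clusters have the required charges and distances. The local limits are exhausted by simply connected sets, so they are planes. ∎

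### 3.2 Uniformization of crystalline sequences

In this section and the next, $G_n$ is crystalline and $\Delta$ is the Friedrichs Laplacian of $|G_n|$. For a core with the metric (2.3), put
$$e(X)=\frac16\sum_{p\ne q}\frac{\kappa_p\kappa_q}{1-\kappa_p}\log|\zeta_p-\zeta_q|-\sum_pB(\kappa_p)+k(X)B(1/6).$$

**Proposition 3.6.** *Along a subsequence, $G_n$ tends to some $S\in\mathcal M$, and $|G_n|$ is roughly isometric to $\sqrt n\,S$ with constants independent of $n$. Moreover, ${\rm Area}\cdot\lambda_j(\Delta)\to\lambda_j(\Delta_S)$ for every $j$, and*
$$\log\frac{\det\Delta}{\rm Area}=\log\det\Delta_S-\frac{11}{30}\log{\rm Area}+\sum_ie(X^i)+o(1).\tag{3.7}$$

*Proof.* Let $a_i$ be the conformal coordinate $z$ of a chosen defect of $Z_i$. We may assume that $a_1,a_2,a_3$ do not depend on $n$ and that all the $a_i$ have finite limits.

By local convergence, $z$ is a univalent function on subsets which exhaust $X^i\cong\mathbb C$. It omits two fixed values. Such functions form a normal family, and every limit is constant. In particular, they have no poles on a given compact set once $n$ is large. Place $\zeta=0$ at the chosen defect. Koebe's theorems give numbers $\varepsilon_i\to0$ with
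$$z=a_i+\varepsilon_i(\zeta+o(1))\quad\text{locally uniformly},\qquad|\varepsilon_i|=o(|a_i-a_j|)\quad(j\ne i).$$
Put $A_i=A\prod_{j\le12,\,j\ne i}|a_i-a_j|^{-1/6}$. Comparing (2.1) with (2.3), we find
$$A_i|\varepsilon_i|^{1-k(X^i)/6}\to1.\tag{3.8}$$

Consider the auxiliary metric $g_0=A^2\prod_{i\le12}|z-a_i|^{-1/3}|dz|^2$. Outside the discs $|z-a_i|<L|\varepsilon_i|$, its ratio to the metric of $|G_n|$ is $1+O(1/L)$. For fixed $L$, these discs have bounded diameter, perimeter and area in both metrics. So the two areas are asymptotically equal, and the distances agree up to a factor $1+O(1/L)$ and an additive constant $C(L)$.

The limits of $a_1,\ldots,a_{12}$ are distinct. Otherwise, after Möbius transformations, some set $I$ of two to six of these points would stay bounded and have diameter $1$, while the others tend to infinity. A constant multiple of $g_0$ would then subconverge to a metric $\prod_{i\in I}|z-a_i|^{-1/3}|dz|^2$ of infinite area, with the points of $I$ staying at bounded distance. This is impossible, as their squared distances are at least ${\rm Area}/C$.

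The limit configuration defines $S$, and the statements on distances follow. Since $\kappa_p\le\frac12$, the normalized area densities converge in $L^{3/2}$ of the round sphere. The Dirichlet integral is conformally invariant and $H^1\subset L^6$. So the eigenvalues converge by the min-max principle.

Finally, for $p\in Z_i$, (3.8) gives
$$\phi_p=-(1-\kappa_p)\log|\varepsilon_i|-\sum_{q\in Z_i\setminus\{p\}}\kappa_q\log|\zeta_p-\zeta_q|+o(1).$$
For $g_0$, the corresponding quantity at $a_i$ is $-\frac56\log|\varepsilon_i|+o(1)$. Subtract the formulas (2.2) for the two metrics. The terms $\log|\varepsilon_i|$ cancel, and we get (3.7). ∎

### 3.3 Comparison of heat traces, a proof of Theorem 3.2

The cell of the dual tessellation around a vertex $v$ has area $m_v=\deg v/(4\sqrt3)$. We identify functions on the vertices with functions constant on the cells. Let $\Pi$ be the orthogonal projection onto such functions, and let $I$ be the piecewise linear interpolation.

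The form $\int|\nabla If|^2$ defines on such functions the operator $L=4(1-P)$, where $P$ is the transition operator of simple random walk. Let $q_t$ and $q_t'$ be the kernels of $e^{-t\Delta}$ and $e^{-tL}\Pi$.

The surface $S$ is bi-Lipschitz to a round sphere, and the degrees of $G_n$ are bounded. By Proposition 3.6 and [CS], both $G_n$ and $|G_n|$ satisfy the Poincaré inequality uniformly in $n$, and their balls of radius $r\in[1,\sqrt n]$ have measure comparable to $r^2$. Hence the spectral gaps are at least $1/(Cn)$. By the parabolic Harnack inequalities of [De] and [St], there is $\gamma\in(0,1)$ such that
$$q_t(x,y)\le\frac Ct,\qquad|q_t(x,y)-q_t(x',y)|\le\frac Ct\Big(\frac{1+d(x,x')}{\sqrt t}\Big)^\gamma\qquad(0<t\le n).\tag{3.9}$$
The same bounds hold for $q_t'$. Below, $\delta>0$ denotes an exponent independent of $n$, which may decrease from line to line.

**Lemma 3.7.** *For $t\ge1$ we have $\|e^{-t\Delta}-e^{-tL}\Pi\|\le Ct^{-\delta}$. For $1\le t\le n$ we have $|q_t(x,x)-q_t'(x,x)|\le Ct^{-1-\delta}$.*

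*Proof.* Let $\|f\|=\|g\|=1$, $u=(1+t\Delta)^{-1}f$ and $u'=(1+tL)^{-1}\Pi g$. Then $\|\Delta u\|\le1/t$. The norms of $\nabla u$, $\nabla Iu'$, $u-\Pi u$ and $u'-Iu'$ are $O(t^{-1/2})$. Test the equation for $u$ against $Iu'$, and the equation for $u'$ against $\Pi u$. This gives
$$\langle u,g\rangle-\langle f,u'\rangle=t\int\nabla(I\Pi u-u)\cdot\nabla Iu'+O(t^{-1/2}).$$

Away from the defects, $I\Pi$ preserves affine functions, so there $\nabla(I\Pi u-u)$ is locally controlled by the Hessian of $u$. We use Bochner's formula with a cut-off for this Hessian, and Caccioppoli's inequality near the defects, to obtain
$$\|\nabla(I\Pi u-u)\|\le C\|\Delta u\|+C\sum_p{\rm osc}_{B(p,30)}\,u.$$
By (3.9) and the spectral gap, the oscillation of $e^{-s\Delta}f$ on these balls is at most $Cs^{-1/2-\gamma/4}$ for all $s>0$. Integration against $t^{-1}e^{-s/t}ds$ bounds the oscillation of $u$ by $Ct^{-1/2-\gamma/4}$. So the two resolvents differ by $O(t^{-\gamma/4})$ in norm.

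The function $r\mapsto e^{1-1/r}$ is smooth on $[0,1]$, hence operator Lipschitz. This gives the first claim. For the second, average $q_t-q_t'$ in both variables over the ball of radius $t^{1/2-\delta/4}$ around $x$, and use (3.9). ∎

Let $q_t^0=\frac{\sqrt3}{8\pi t}+O(t^{-2})$ be the return probability of $e^{-tL}$ on the triangular lattice. Put
$$\vartheta_n(t)=\int_{|G_n|}\Big[\Big(q_t(x,x)-\frac1{4\pi t}\Big)-\Big(q_t'(x,x)-\frac{q^0_t}{m_x}\Big)\Big]dx,\tag{3.10}$$
where $m_x$ is the area of the cell containing $x$. For a core $X$, define $\vartheta_X(t)$ by the same formula.

**Lemma 3.8.** *For each $t$ we have $\vartheta_n(t)\to\sum_i\vartheta_{X^i}(t)$. Uniformly in $n$, we have $\vartheta_n(t)=\vartheta_n(0^+)+O(t)$ for $t\le1$, and $\vartheta_n(t)=O(t^{-\delta})$ for $t\ge1$. Each $\vartheta_{X^i}$ satisfies the same bounds.*

*Proof.* Let $x$ be at a large distance $d$ from the defects. We claim that $B(x,d/C)$ is a Euclidean disc. The exponential map at $x$ is a local isometry on the disc of radius $d$. If it identifies two points near the origin, it does so by a translation, because a rotation by a multiple of $\pi/3$ would have its center in the disc. A translation much shorter than $d$ would contradict the lower bound on the area of $B(x,d/2)$. This proves the claim.

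Consequently, for $t\ge1$ each of the two brackets in (3.10) is at most a constant times the probability of leaving this disc by time $t$. That probability is $O(e^{-d/(C\sqrt t)})$. The same localization applies for $t\le1$, where the expansion of the heat trace on a cone [Ch] is used near each defect. This gives the convergence and the estimate for $t\le1$.

For $1\le t\le n$, the points with $d>t^{1/2+\delta/4}$ contribute a negligible amount. The other points fill an area $O(t^{1+\delta/2})$, and we apply Lemma 3.7 to them. These bounds control the absolute value of the integrand, so they pass to each core.

For $t\ge n$ we have ${\rm Area}/(4\pi t)-nq_t^0=O(1/t)$. The difference of the heat traces is $O(e^{-t/(Cn)})$ by the spectral gap. It is also $O(n^{-\delta})$, by Lemma 3.7 and because both traces are bounded at time $t/2$. The geometric mean of these two bounds is $O(t^{-\delta/2})$. ∎

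*Proof of Theorem 3.2.* Let $\det'L$ be the product of the non-zero eigenvalues of $L$. The matrix-tree theorem gives
$$\frac{\det'L}{\rm Area}=\sqrt3\,\tau(G_n)\prod_v\frac4{\deg v}.$$
Write $\log\det'L$ using $\log\lambda=\int_0^\infty(e^{-t}-e^{-\lambda t})\,dt/t$. On the lattice, the same identity gives $\int_0^\infty(e^{-t}-q_t^0)\,dt/t=\log(2\beta/3)$. Subtracting the Mellin representation of $\log\det\Delta$, we obtain
$$\log\frac{\sqrt3\,\tau(G_n)}{\beta^n}=\log\frac{\det\Delta}{\rm Area}+\sum_p\log\frac{\deg p}6+\int_0^\infty\big(\vartheta_n(t)-\vartheta_n(0^+)e^{-t}\big)\frac{dt}t.\tag{3.11}$$
We now define
$$\log w(X)=e(X)+\sum_p\log\frac{\deg p}6+\int_0^\infty\big(\vartheta_X(t)-\vartheta_X(0^+)e^{-t}\big)\frac{dt}t.\tag{3.12}$$
Since ${\rm Area}=\frac{\sqrt3}2(n-2)$, the limit (3.1) follows from (3.7), (3.11), Lemma 3.8 and dominated convergence.

Lemma 3.7 with $t=n$ and Proposition 3.6 give ${\rm Area}\cdot\lambda_j(L)\to\lambda_j(\Delta_S)$. The operators $L$ and $\frac23\Delta_{G_n}$ have the same Dirichlet form, and their masses differ only at the defects. Averaging along a simple path of length comparable to $\sqrt n$ gives
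$$|f(p)|^2\le Cn^{-1/2}\big(\|f\|^2+n\|\nabla If\|^2\big).$$
So these masses do not affect the limits in the min-max principle, and (1.1) follows. ∎

## 4 Polyakov-type inequality for spanning trees

It remains to prove Theorem 3.4. We write $\log\tau$ exactly as a sum of terms attached to the edges, and we estimate each term sharply. Section 4.1 states these two steps and derives the theorem. Sections 4.2, 4.3 prove them.

### 4.1 Localization to the edges, a proof of Theorem 3.4

Fix a face $f_0$ containing $v_0$. Each edge $e$ of $G$ has four neighbors $x_1,\ldots,x_4$, listed counterclockwise. Here $x_1,x_3$ are its endpoints and $x_2,x_4$ are the centers of the adjacent faces.

Let $H$ be the plane bipartite graph whose white vertices are the edges of $G$, and whose black vertices are the vertices and faces of $G$ other than $v_0,f_0$. Each $e$ is joined to its black neighbors $x_j$. By Temperley's bijection [KPW], the perfect matchings of $H$ correspond to the spanning trees of $G$.

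For a step function $v$ on $(0,1)$, put
$$\mathcal Cv(t)=\frac1\pi\int_0^1\frac{v(s)\,ds}{s-t}.$$
On the real line we take boundary values from the upper half-plane, so that ${\rm Im}\,\mathcal Cv=v$ on $(0,1)$.

**Proposition 4.1.** *There are step functions $\chi_{e,j}:(0,1)\to\{0,1\}$, vanishing when $x_j\in\{v_0,f_0\}$, which for almost every $t$ form the indicator of a perfect matching of $H$, and which satisfy*
$$\log\tau(G)=\frac\pi4\sum_e\int_0^1u_e\,{\rm Re}\,\mathcal Cv_e\,dt.$$
*Here $u_e=\chi_{e,1}-\chi_{e,2}-\chi_{e,3}+\chi_{e,4}$ and $v_e=\chi_{e,1}+\chi_{e,2}-\chi_{e,3}-\chi_{e,4}$.*

Put
$$c=\frac1{\sqrt3},\qquad b=\frac2\pi\log c,\qquad F=\frac2\pi\int_0^c\frac{\arctan s}s\,ds.$$
By [Wu], or by [K3, Theorem 1.1], we have $\log\beta=3F-\log c$. We also put
$$\ell(t)=\frac1\pi\log\frac t{1-t},\qquad\rho=\frac34(1+\ell^2).$$
Then $\int_0^1\rho=1$ and $\int_0^1\rho^2=\frac65$.

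**Proposition 4.2.** *There is $C>0$ such that for all step functions $u,v:(0,1)\to\{\pm1\}$ and all $\lambda,\mu,\nu\in\mathbb R$,*
$$\int_0^1\Big[u\,{\rm Re}\,\mathcal Cv+buv+\rho\big(\lambda u+\mu v+\nu(uv+\tfrac13)\big)\Big]dt\le\frac{4F}\pi-b+\frac{\sqrt3}2(\lambda^2-\lambda\mu+\mu^2)+\frac{3\sqrt3}{10}\nu^2+C(|\lambda|+|\mu|+|\nu|)^3.$$

*Proof of Theorem 3.4.* Suppose first that $\psi$ is an arbitrary continuous function, affine on each face. For an edge $e$, write $\psi_j=\psi(x_j)$ and
$$d_1=\psi_1-\psi_3,\qquad d_2=\psi_2-\psi_4,\qquad d_3=\psi_1+\psi_3-\psi_2-\psi_4.$$
Take $(\lambda,\mu,\nu)=\frac1\pi(d_1-d_2,\,d_1+d_2,\,d_3)$. Put $\theta_1=\theta_3=\frac16$ and $\theta_2=\theta_4=\frac13$. We have $u_ev_e=2(\chi_{e,1}+\chi_{e,3})-1$, and
$$\sum_j\psi_j(\chi_{e,j}-\theta_j)=\frac\pi4\Big(\lambda u_e+\mu v_e+\nu\big(u_ev_e+\tfrac13\big)\Big).$$
On the rhombus $\Diamond_e=x_1x_2x_3x_4$, the Dirichlet integral of $\psi$ equals $(d_1^2+3d_2^2+3d_3^2)/(2\sqrt3)$. The quadratic term of Proposition 4.2, multiplied by $\pi/4$, is therefore
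$$\frac{\sqrt3}{8\pi}\Big(d_1^2+3d_2^2+\frac35d_3^2\Big)\le\frac3{4\pi}\int_{\Diamond_e}|\nabla\psi|^2.$$
Now sum over $e$. At almost every time each black vertex is matched exactly once, so Proposition 4.1 gives
$$\log\tau+(n-1)\log c+\sum_p\kappa_p\psi(p)-\psi(v_0)-\psi(f_0)\le(3n-6)F+\frac3{4\pi}\int|\nabla\psi|^2+C\int|\nabla\psi|^3.\tag{4.1}$$

Next, let $\psi$ be as in the theorem. Put $\bar\psi=I\Pi\psi$, with $I$ and $\Pi$ as in Section 3.3. This function equals $\psi$ near $v_0$ and near the defects.

Consider an edge with direction $\xi$ which does not end at a defect. The increment of $\bar\psi$ along it is the mean of $\partial_\xi\psi(x+s\xi)$, where $x$ runs over the cell of the initial vertex and $s\in[0,1]$. The cells have area $\sqrt3/2$, and the three lattice directions satisfy $\sum_\xi(\partial_\xi\psi)^2=\frac32|\nabla\psi|^2$. Also, $\int|\nabla\bar\psi|^2$ equals $c$ times the sum of the squared increments. Jensen's inequality therefore gives
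$$\int|\nabla\bar\psi|^2\le\int|\nabla\psi|^2,\qquad\int|\nabla\bar\psi|^3\le C\int|\nabla\psi|^3.$$

Finally, increase $\bar\psi$ by a small constant $\epsilon$ at each vertex of positive charge. This changes the gradient only where it was zero. The left-hand side of (4.1) increases by at least $\epsilon N/12-2\epsilon$, and the right-hand side by at most $C\epsilon^2N$. Since $6F-\log c>2\epsilon$, the theorem follows. ∎

### 4.2 Twisted determinants, a proof of Proposition 4.1

The times at which the matching changes come from the zeros of Kasteleyn determinants twisted by flat line bundles. The reality of these zeros is analogous to the Harnack property of [KOS]. The bilinear form below is modeled on the one of Goncharov–Kenyon [GK].

Give the edges $\varepsilon$ of $H$ weights $y_\varepsilon>0$. Let $Z$ be the partition function, and let $\mathbb E$ be the expectation over the random matching $M$. Write $\mathbf 1_\varepsilon$ for the indicator of $\varepsilon\in M$, and fix a matching $M_0$.

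Let $\varepsilon^-$ and $\varepsilon^+$ be the faces of $H$ met before and after $\varepsilon$ when turning counterclockwise around its white end. The height function vanishes on the outer face and satisfies $h_{\varepsilon^+}-h_{\varepsilon^-}=\mathbf 1_\varepsilon-\mathbf 1_{\varepsilon\in M_0}$. For a face $\varphi$, put
$$P_\varphi(z)=\mathbb E\,z^{h_\varphi},\qquad Q_{\varphi,\varepsilon}(z)=\mathbb E\big[z^{h_\varphi}\mathbf 1_\varepsilon\big],\qquad r_\varepsilon(z)=z^{\mathbf 1_{\varepsilon\in M_0}}\frac{P_{\varepsilon^+}(z)}{P_{\varepsilon^-}(z)}.$$
The product of the $r_\varepsilon$ around any vertex equals $z$.

All inner faces of $H$ are quadrilaterals. Choose signs on the edges whose product around each inner face is $-1$. For an inner face $\varphi$, let $K(z)$ be the matrix with entries $K_\varepsilon=\pm y_\varepsilon z^{n_\varepsilon}$. Here $n_\varepsilon$ is the signed number of crossings of $\varepsilon$ by a dual path from the outer face to $\varphi$. By Kasteleyn's theorem, $\det K(z)=ZP_\varphi(z)$ up to a sign and a power of $z$. With the same factor, $ZQ_{\varphi,\varepsilon}$ is $K_\varepsilon$ times its cofactor.

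Call the weights *generic* if, for all inner faces $\varphi$ and all $\varepsilon$, the functions $P_\varphi$ and $Q_{\varphi,\varepsilon}$ have no common zero in $\mathbb C^*$.

The non-generic weights lie in a proper algebraic subset. Indeed, $H$ is connected, and each of its edges belongs to a matching, because $G$ and its dual are $2$-connected. By Frobenius's theorem (cf. [BR, §9.2]), $\det K$ is irreducible as a polynomial in the $K_\varepsilon$. Hence $ZP_\varphi$ is irreducible in $\mathbb C[y^{\pm1},z^{\pm1}]$. It does not divide the cofactor of $\varepsilon$, which is independent of $y_\varepsilon$. So the resultants in $z$ are non-zero.

**Lemma 4.3.** *The functions $P_\varphi$ have no zeros in $\mathbb C\setminus(-\infty,0]$. For ${\rm Im}\,z>0$ we have $0\le\arg r_\varepsilon(z)\le\arg z$.*

*Proof.* By Hurwitz's theorem, it is enough to prove the first claim for generic weights. Let $P_\varphi(z)=0$ with $z\ne0$. The adjugate of $K(z)$ has rank one, and its entries at the edges of $H$ are non-zero. So $K(z)$ has a null vector $g$ on the black vertices with no zero coordinate. Let $\xi_\varepsilon$ be $K_\varepsilon$ times the value of $g$ at the black end of $\varepsilon$.

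To each corner at a white vertex, formed by counterclockwise consecutive edges $\varepsilon,\varepsilon'$, attach the number $-\xi_{\varepsilon'}/\xi_\varepsilon$. Let $\Sigma$ be the sum of the moduli of the principal arguments of all these numbers.

At a white vertex the $\xi_\varepsilon$ sum to zero, so they do not lie in an open half-plane. Hence the angles between consecutive ones sum to at least $2\pi$. If $H$ has $f$ faces, Euler's formula gives
$$\Sigma\le\pi|E(H)|-\pi|V(H)|=\pi(f-2).$$
On the other hand, the product of the attached numbers over an inner face other than $\varphi$ is negative. Over $\varphi$ it is a negative multiple of $z^{\pm1}$. The product over all corners is $(-1)^{|E(H)|}=(-1)^f$. So over the outer face it is a negative multiple of $z^{\mp1}$. Therefore
$$\Sigma\ge\pi(f-2)+2(\pi-|\arg z|),$$
and we conclude that $z<0$.

For the second claim, let $\varphi=\varepsilon^-$, $Q=Q_{\varphi,\varepsilon}$ and $Q'=P_\varphi-Q$. Multiply $y_\varepsilon$ by any $s>0$. The first claim shows that $Q'+sQ$ and $Q'+szQ$ have no zeros off $(-\infty,0]$. By Hurwitz's theorem, neither do $Q$ and $Q'$.

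Thus $q=Q/Q'$ and $zq$ omit $(-\infty,0]$ on the slit plane, and $\arg(zq)=\arg z+\arg q$ there. It follows that $\arg q$ equals $0$ on the positive axis and lies in $\{-\pi,0\}$ on the upper side of the negative axis. By the maximum principle, $-\arg z\le\arg q\le0$ for ${\rm Im}\,z>0$. Since $r_\varepsilon=(1+zq)/(1+q)$, the claim follows. ∎

*Proof of Proposition 4.1.* Substitute $z=1-1/t$. By Lemma 4.3, $\log r_\varepsilon$ is holomorphic off $[0,1]$ and vanishes at infinity. Its imaginary part lies in $[0,\pi]$ on the upper half-plane. Hence
$$\log r_\varepsilon=\pi\,\mathcal C\chi_\varepsilon,\qquad\text{where }\chi_\varepsilon(t)=\mathbf 1_{\{r_\varepsilon<0\}}.$$
Around each vertex these logarithms sum to $\log z=\pi\,\mathcal C1$. So the $\chi_\varepsilon$ describe a perfect matching for almost every $t$. The expansion at infinity gives $\int\chi_\varepsilon=\mathbb E\,\mathbf 1_\varepsilon$.

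The form $[a,a']=\pi\int_0^1a'\,{\rm Re}\,\mathcal Ca$ is antisymmetric and continuous on $L^2$. We have $\frac14[v_e,u_e]=\frac12\sum_{j\bmod4}[\chi_{e,j+1},\chi_{e,j}]$. We shall prove, for all weights, that $\log Z$ equals
$$\mathcal A=\frac14\sum_e[v_e,u_e]+\sum_\varepsilon\log y_\varepsilon\int_0^1\chi_\varepsilon.$$
The proposition is the case $y\equiv1$.

Let the weights be generic. Then the polynomials of adjacent faces have no common zeros in $\mathbb C^*$, and all zeros are simple by Lemma 4.3. In particular, $u_e$ and $v_e$ have no common jumps in $(0,1)$. So $\mathcal A$ is a smooth function of the weights and of the zeros. We claim that its partial derivative in each zero vanishes.

Let $t_*$ be a zero of $P_\varphi$. Label the edges of $\varphi$ cyclically so that $\varphi=\varepsilon_1^-=\varepsilon_2^+=\varepsilon_3^-=\varepsilon_4^+$, and abbreviate $\varepsilon_i$ to $i$ in subscripts. The derivative of $\chi_i$ in $t_*$ is $(-1)^i\delta_{t_*}$.

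Consider a white corner of $\varphi$, between the edges $(e,j)$ and $(e,j+1)$. The derivative of $\frac14[v_e,u_e]$ is
$$\tfrac12\big[\chi_{e,j}+\chi_{e,j+1}-\chi_{e,j-1}-\chi_{e,j+2},\,\delta_{t_*}\big]=\log|r_{e,j}\,r_{e,j+1}|-\tfrac12\log|z|.$$
Adding the two white corners and the terms with weights, we get
$$\frac{\partial\mathcal A}{\partial t_*}=\log\Big|\frac{r_1r_2r_3r_4}z\cdot\frac{y_2y_4}{y_1y_3}\Big|.$$
We have $r_i=1+(z-1)Q_{\varphi,i}/P_\varphi$ for odd $i$, and $1/r_i=1+(z^{-1}-1)Q_{\varphi,i}/P_\varphi$ for even $i$. At $t_*$ the adjugate of $K$ has rank one, so the cofactors cancel in the alternating product:
$$|r_1r_2r_3r_4|=|z|^2\Big|\frac{Q_{\varphi,1}Q_{\varphi,3}}{Q_{\varphi,2}Q_{\varphi,4}}\Big|=|z|^2\Big|\frac{K_1K_3}{K_2K_4}\Big|=|z|\,\frac{y_1y_3}{y_2y_4}.$$
This proves the claim. Therefore, at generic weights,
$$d\mathcal A=\sum_\varepsilon\mathbb E\,\mathbf 1_\varepsilon\,d\log y_\varepsilon=d\log Z.$$

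Join a generic $y$ to the indicator of $M_0$ by a segment. All but finitely many of its points are generic. The $\chi_\varepsilon$ depend continuously on the weights in $L^2$, so $\mathcal A-\log Z$ is constant on the segment. At the end of the segment the $\chi_\varepsilon$ become constant, and both $\mathcal A$ and $\log Z$ tend to $0$. Hence $\mathcal A=\log Z$ for generic weights, and by continuity for all weights. ∎

### 4.3 A sharp bound for the Hilbert transform, a proof of Proposition 4.2

We use a special function, in the manner of Pichorides [Pi]. On the strip $|{\rm Im}\,W|\le1$, define
$$\Phi(W)=-\frac W2+\frac{iW^2}4-\frac{2i}\pi\int_{-\infty}^W\log\big(1+ie^{\pi s/2}\big)\,ds.$$
A direct computation gives ${\rm Re}\,\Phi(x+i)=|x|$, ${\rm Re}\,\Phi(x-i)=0$, and ${\rm Re}\,\Phi''>0$ inside the strip. It also gives
$$2\,{\rm Re}\,\Phi(b)=\frac{4F}\pi-b,\qquad2\,{\rm Re}\,\Phi'(b)=-\frac13,\qquad\Phi''(b)=\frac{\sqrt3+i}4.$$
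By the maximum principle, ${\rm Re}\,\Phi(x+iy)\ge\frac{1+y}2|x|$.

Put $\delta=5(|\lambda|+|\mu|+|\nu|)$. It is enough to treat $0<\delta\le1$. Indeed, the case $\delta=0$ follows by continuity, and it implies the case $\delta>1$ after enlarging $C$.

The function $\ell$ maps the upper half-plane onto the strip $0<{\rm Im}\,\ell<1$. On $E=\mathbb R\setminus[0,1]$ we have $\ell=\xi+i$ with $\xi$ real, and $|dt|=\pi\,d\xi/(4\sinh^2(\pi\xi/2))$. Thus ${\rm Im}\,\rho=\frac32\xi$ on $E$, and $\int_E({\rm Im}\,\rho)^2dt=\frac32$.

We replace $\rho$ by the holomorphic truncation
$$\rho_\delta=\frac3{2\delta^2}\log\frac{\cosh\delta\ell}{\cos\delta}.$$
It is real on $(0,1)$, it is $O(1/t)$ at infinity, and it satisfies $|{\rm Im}\,\rho_\delta|\le\frac5{2\delta}{\rm Im}\,\ell$. On $(0,1)$ we have $|\rho_\delta-\rho|\le C\delta^2(1+\ell^4)$. On $E$ we have $|\rho_\delta-\rho|\le C\delta^2(|\xi|+\xi^4)$ and $|\rho_\delta|\le C(|\xi|+\xi^2)$.

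Put $W=\mathcal Cv+\lambda\rho_\delta$ and $\sigma=\nu\rho_\delta$. Since $|{\rm Im}\,\mathcal Cv|\le{\rm Im}\,\mathcal C1=1-{\rm Im}\,\ell$, the points $b+\sigma\pm W$ stay in the strip. So the function
$$\Xi=\Phi(b+\sigma+W)+\Phi(b+\sigma-W)-2\Phi(b)-2\Phi'(b)\sigma-i\mu\rho_\delta W$$
is holomorphic in the upper half-plane. It is $O(t^{-2})$ at infinity. Its finitely many boundary singularities grow at most like a squared logarithm. Hence
$$\int_0^1{\rm Re}\,\Xi\,dt=-\int_E{\rm Re}\,\Xi\,dt.\tag{4.2}$$

On $(0,1)$ we have ${\rm Im}\,W=v=\pm1$, and so
$${\rm Re}\,\Xi=\big|{\rm Re}\,\mathcal Cv+\lambda\rho_\delta+(b+\sigma)v\big|-\Big(\frac{4F}\pi-b\Big)+\frac\sigma3+\mu\rho_\delta v.$$
As $|u|=1$, the left-hand side in Proposition 4.2 is at most
$$\frac{4F}\pi-b+\int_0^1{\rm Re}\,\Xi\,dt+C\delta^3.\tag{4.3}$$

On $E$ we have $W=x+iy$, where $x$ is real and $y=\lambda\,{\rm Im}\,\rho_\delta$. Put $m=\mu\,{\rm Im}\,\rho_\delta$ and $\eta=|\sigma|+|y|+|m|$. Then ${\rm Re}\,\Xi=g(x)+\frac{\lambda\mu}2{\rm Im}(\rho_\delta^2)$, where
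$$g(x)={\rm Re}\big[\Phi(b+\sigma+x+iy)+\Phi(b+\sigma-x-iy)-2\Phi(b)-2\Phi'(b)\sigma\big]+mx.$$
We claim that for all real $x$,
$$g(x)\ge{\rm Re}\big(\Phi''(b)\sigma^2\big)-\frac{y^2-ym+m^2}{\sqrt3}-C\eta^3.\tag{4.4}$$
The first two terms on the right are the minimum over $x$ of the Taylor polynomial
$${\rm Re}\big(\Phi''(b)(\sigma^2+(x+iy)^2)\big)+mx.$$
The function $g$ is convex. For small $\eta$ its minimum is therefore attained at some $x=O(\eta)$, and (4.4) follows from Taylor's formula. For the remaining $\eta$, note that $|{\rm Im}\,\sigma|+|y|\le\frac12$ and $|m|\le\frac12$. The lower bound on ${\rm Re}\,\Phi$ then gives $g\ge-C(1+\eta)$, which suffices.

It remains to integrate (4.4) over $E$. We have $\int_E\eta^3dt\le C\delta^3$. By Cauchy's theorem, $\int_E\rho_\delta^2=-\int_0^1\rho_\delta^2$, which is real and equal to $-\frac65+O(\delta^2)$. Hence
$$-\int_E{\rm Re}\,\Xi\,dt\le\frac{\sqrt3}4\cdot\frac65\,\nu^2+\frac32\cdot\frac{\lambda^2-\lambda\mu+\mu^2}{\sqrt3}+C\delta^3.$$
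Together with (4.2) and (4.3), this proves Proposition 4.2. ∎
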